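\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\renewcommand{\proofname}{Demonstration}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\F}{\mathcal F}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Brownian Motion and Its Shadows:\\ Multifractality at the Multiple Points of the Frontier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent{\it Pulvis et umbra sumus.} {\sc Horace}, Odes, IV, 7.\\
{\it We are dust and shadow.}\medskip

The frontier of a planar Brownian path has double points but no triple points. We show that a Brownian path in space, seen from exceptional directions, has triple and even quadruple points on its outline, and that no direction gives a quintuple point. The exceptional directions have Hausdorff dimensions $(25+\sqrt{145})/24$ and $(1+\sqrt{193})/24$.

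These numbers are the maxima of exact multifractal spectra. For each multiplicity, we compute the almost sure dimension of the lines of sight at which the potential vanishes with a given exponent and the frontier spirals at a given rate. The theorem holds in every dimension $d\geq2$. Its first case is the mixed spectrum predicted by Duplantier and Binder.
\end{abstract}

\section{A short history of the Brownian frontier}

\subsection{Dimension and multiple points}

The {\it frontier} of a planar path is the boundary of the unbounded component of its complement. For a Brownian path its size is governed by the disconnection exponents. Start $k$ independent Brownian motions uniformly on a circle of radius $r$, and stop them on the concentric unit circle. They fail to separate the centre from infinity with probability $r^{\xi(k)+o(1)}$, where, by a theorem of Lawler, Schramm and Werner,\footnote{G. F. Lawler, O. Schramm and W. Werner, {\it Acta Math.} {\bf 187}, pp.~275--308 (2001); {\bf 189}, pp.~179--201 (2002).}
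\begin{equation}\label{xi}
\xi(k)=\frac{(s_k-1)^2-4}{48},\qquad s_k=\sqrt{24k+1}.
\end{equation}
Each visit of the path to a point contributes two arms. The frontier thus has dimension $2-\xi(2)=4/3$, as Mandelbrot had conjectured.\footnote{The link with the exponent is due to G. F. Lawler, {\it Electron. Commun. Probab.} {\bf 1}, pp.~29--47 (1996).} Kiefer and M\"orters showed that its double points have dimension $2-\xi(4)$, and Burdzy and Werner that it has no triple point.\footnote{R. Kiefer and P. M\"orters, arXiv:0808.0425; K. Burdzy and W. Werner, {\it Ann. Probab.} {\bf 24}, pp.~125--147 (1996). For loop soups and for borderline cases, see Y. Gao, X. Li and W. Qian, arXiv:2205.11468, and Y. Gao, X. Li, R. Liu and W. Qian, arXiv:2507.20324.}

\subsection{Potential and spirals}

Let $u$ be the potential outside the path, that is, the Green function with pole at infinity. We say that a frontier point $w$ is {\it of type} $(\alpha,\lambda)$ if, along some field line ending at $w$,
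\begin{equation}\label{type}
\frac{\log u(z)}{\log|z-w|}\to\alpha,\qquad \frac{\arg(z-w)}{\log|z-w|}\to\lambda .
\end{equation}
Duplantier's essay on Brownian motion culminates in a prediction for the dimension of these points, obtained with Binder by quantum gravity:\footnote{B. Duplantier, {\it Brownian Motion, ``Diverse and Undulating''}, arXiv:0705.1951, Section 4; B. Duplantier and I. A. Binder, {\it Phys. Rev. Lett.} {\bf 89}, 264101 (2002), and arXiv:0802.2280.}
\begin{equation}\label{DB}
f(\alpha,\lambda)=\alpha+\frac{25}{12}-\frac{25}{12}\,\frac{\alpha^2}{2\alpha-1-\lambda^2}.
\end{equation}

The spectrum without rotation is established. Lawler related it to the intersection exponents, Beliaev and Smirnov computed its averaged form for SLE, and Gwynne, Miller and Sun proved the almost sure statement.\footnote{G. F. Lawler, {\it The frontier of a Brownian path is multifractal}, preprint (1997); D. Beliaev and S. Smirnov, arXiv:0801.1792, completed by D. Beliaev, B. Duplantier and M. Zinsmeister, arXiv:1605.03112; E. Gwynne, J. Miller and X. Sun, arXiv:1412.8764.} Binder and Duplantier have announced a rigorous treatment of rotation for SLE.\footnote{See the references of B. Duplantier, Y. Han, C. Nguyen and M. Zinsmeister, arXiv:2206.09192.} These results describe the frontier as a curve, and do not record how often the path visits its points. From three visits onward, the formal dimensions are all negative.

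\subsection{Shadows of a Brownian path}

Under a microscope one sees the projection of a motion in space. Each fixed direction gives a planar Brownian path, but some random directions may behave differently.\footnote{Properties holding for all projections at once were studied by O. Adelman, K. Burdzy and R. Pemantle, {\it Sets avoided by Brownian motion}, arXiv:math/9701225.} We shall find the missing points in those directions.

Let $(B_t)_{0\le t\le1}$ be a Brownian motion in $\R^d$, $d\ge2$. A {\it flat} is an oriented affine subspace $E$ of codimension two: a point if $d=2$, a line of sight if $d=3$. Flats form a manifold of dimension $2(d-1)$. Let $\pi_E:\R^d\to\C$ be the linear orthogonal projection along $E$, and put $P_E=\pi_E-\pi_E(E)$. The {\it shadow} is $\pi_EB[0,1]$.

Let $\F_m$ be the set of flats $E$ which $B$ visits at $m$ or more times of $(0,1)$, and whose image $\pi_E(E)$ is on the frontier of the shadow. Let $\F_m(\alpha,\lambda)$ be the subset where this image is of type $(\alpha,\lambda)$. For $2\alpha>1+\lambda^2$, put
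\begin{equation}\label{I}
I_k(\alpha,\lambda)=\frac{(s_k-2)^2}{24}\,\frac{\alpha(1+\lambda^2)}{2\alpha-1-\lambda^2}+\frac{\alpha}{24}-\frac1{12}.
\end{equation}

\begin{theorem}\label{T1}
Fix $d\ge2$, $m\ge1$ and $(\alpha,\lambda)$ with $2\alpha>1+\lambda^2$, and let $I=I_{2m}(\alpha,\lambda)$. Almost surely:
\begin{itemize}
\item[(a)] If $I<2\min(m,d-1)$, then
$$\dim_H\F_m(\alpha,\lambda)=2(d-1)-I.$$
\item[(b)] If $I>2(d-1)$, the set is empty. Otherwise its dimension is at most $2(d-1)-I$.
\item[(c)] If $d=3$, $m\geq2$ and $I<4$, the directions of the lines in this set have dimension $\min(2,4-I)$.
\end{itemize}
\end{theorem}

\begin{theorem}\label{T2}
The same three statements hold for $\F_m$, with $I=\xi(2m)$.
\end{theorem}

The spectrum is therefore completely determined whenever $m\ge d-1$. In the plane, $m=1$ gives $2-I_2=f$, which is (\ref{DB}), and $m=2$ gives the mixed spectrum of the double points of the frontier. In space, Theorem \ref{T2} reads:
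\begin{center}
\renewcommand{\arraystretch}{1.7}
\begin{tabular}{c|ccccc}
$m$&1&2&3&4&$\geq5$\\ \hline
$\dim_H\F_m$&$\frac{10}3$&$\frac{49+\sqrt{97}}{24}\approx2.45$&$\frac{25+\sqrt{145}}{24}\approx1.54$&$\frac{1+\sqrt{193}}{24}\approx0.62$&empty
\end{tabular}
\end{center}
For $m=3$ and $m=4$ these are also the dimensions of the sets of exceptional directions.

The expression (\ref{I}) is the one suggested by the quantum gravity rules of Duplantier and Binder. The idea that negative dimensions become visible in a larger space is Mandelbrot's.\footnote{B. B. Mandelbrot, {\it Physica A} {\bf 163}, pp.~306--315 (1990).} Section 2 defines an exponent for $k$ Brownian arms, Section 3 proves that it equals $I_k$, and Section 4 turns it into a dimension.

\section{Potential theory in logarithmic coordinates}

The pair $(\alpha,\lambda)$ is fixed from now on. Constants $c,C>0$ may depend on it, on $d$ and on the number of arms. In statements involving $\eps$ and $L$, we take $\eps$ small and then $L$ large.

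\subsection{Channels and straight geodesics}

Around a point $w$, write $z-w=e^{-y-ix}$ and $\zeta=x+iy$. A path is always considered together with its translates by $2\pi\Z$. The {\it slab} $[a,b]$ is the set $\{a<y<b\}$. A {\it crossing} is a piece of path inside the slab which joins its two sides.

Suppose that some paths have no endpoint in a slab and cross it at least once. We call the components of their complement in the slab {\it channels}. A channel $D$ is simply connected, is disjoint from its translates, and satisfies $\dist(\zeta,\partial D)\le\pi$. By Koebe's theorems, its hyperbolic density $h$, of curvature $-1$, obeys
\begin{equation}\label{koebe}
\frac1{2\dist(\zeta,\partial D)}\le h(\zeta)\le\frac2{\dist(\zeta,\partial D)},\qquad|\nabla\log h|\le2h .
\end{equation}
In particular, Euclidean length is at most $2\pi$ times hyperbolic length.

Let $L=b-a$. A hyperbolic geodesic $\sigma:[a,b]\to D$ is {\it $\eps$-straight} if it has constant speed in $[\alpha-\eps,\alpha+\eps]$ and, for some real $x_0$,
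$$|\sigma(t)-x_0-(\lambda+i)t|\le\eps L\qquad(a\le t\le b).$$

\begin{lemma}\label{stab}
Let $\sigma$ be $\eps$-straight in $D$.
\begin{itemize}
\item[(a)] Its distance from $\partial D$ is at least $e^{-C\eps L}$.
\item[(b)] If its ends are moved by a hyperbolic distance $O(\eps L)$, the new geodesic is $O(\eps)$-straight.
\item[(c)] Let $D'$ be simply connected and $T=\sqrt L$. Suppose that, for each $z\in\sigma$, the hyperbolic ball of radius $T$ about $z$ in either domain lies in the other domain. Then the geodesic of $D'$ with the same ends is $2\eps$-straight.
\end{itemize}
The hypothesis of (c) holds for two channels whose obstacles, within distance $2\pi T+1$ of $\sigma$, are $e^{-C'\eps L}$-close to each other, for a suitable $C'$.
\end{lemma}

\begin{proof}
In a time $3\eps L$ the geodesic moves by at least $\eps L$, while $h$ changes by a factor at most $e^{C\eps L}$. This gives (a). Part (b) follows from the convexity of the distance between two geodesics.

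For (c), map both domains onto the unit disc, sending $z$ to $0$. The transition map and its inverse both send the disc of radius $\tanh(T/2)$ into the unit disc. By Schwarz's lemma and normality, they approach rotations as $T\to\infty$. Seen in $D'$, the curve $\sigma$ therefore has its speed multiplied by $1+o(1)$, and has geodesic curvature $o(1)$. Such a curve stays within $o(1)$ of the geodesic joining its ends, and its projection on that geodesic has the same speed up to a factor $1+o(1)$.

Finally, by (a) and (\ref{koebe}), the balls in question stay within $2\pi T$ of $\sigma$, and at distance at least $c\,e^{-C\eps L-2T}$ from the obstacles.
\end{proof}

The bound on $\dist(\cdot,\partial D)$ was used only near $\sigma$. We shall also apply the lemma to domains where it holds only there.

Field lines are hyperbolic rays, along which $-\log u$ is the arc length up to $O(1)$. Apply the argument of (c) with $T\to\infty$ along a ray. It shows that {\it $w$ is of type $(\alpha,\lambda)$ if and only if some channel of a half-plane $\{y>a\}$, belonging to the unbounded component, contains a ray of speed $\alpha$ with $\sigma(t)=(\lambda+i)t+o(t)$.} The type is thus a local property.

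\subsection{Brownian crossings}

Planar Brownian motion becomes a time-changed Brownian motion on the cylinder $\C/2\pi\Z$. We orient all crossings upward and use three standard facts.

\begin{itemize}
\item[(X1)] Given their endpoints, the crossings of disjoint slabs are independent Brownian excursions.
\item[(X2)] Whatever its endpoints, a crossing of a slab of large height $L$ closes a loop around the cylinder within the middle third, except with probability $e^{-cL}$.
\item[(X3)] Let $\nu$ be the law of a crossing with uniform starting point and free end. Take a crossing with prescribed endpoints, and a smaller slab at distance at least $1$ from both sides. The first passage across the smaller slab has law at most $C\nu$.
\end{itemize}

To see (X3), note that the horizontal coordinate is an independent Brownian motion on a circle. Given the durations $\tau_1,\tau_2,\tau_3$ of the three pieces, their angular increments have joint density at most $C\prod(1+\tau_i^{-1/2})$, which has bounded mean. The density of their sum is bounded below.

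Consider $k$ independent crossings of a slab of height $L$. Ask that none of them descend by more than $\eps L$, and that one of their channels contain an $\eps$-straight geodesic. Let $p_k(L,\eps)$ be the supremum, over the endpoints, of the probability of this event, and set
$$J_k=\lim_{\eps\downarrow0}\ \liminf_{L\to\infty}\ -\frac1L\log p_k(L,\eps).$$

\subsection{The returns of the path}

A Brownian path may return many times towards a point, and so narrow a channel. Such returns cannot be discarded by monotonicity, because we prescribe $\alpha$ exactly. The next lemma accounts for them.

\begin{lemma}\label{ret}
Consider a planar Brownian path on $[0,1]$, in logarithmic coordinates about a fixed point, or else $k$ independent Brownian excursions from $0$ to $\infty$ in $\HH=\{y>0\}$. Let $J<\inf_{j\ge k}J_j$. There is $\eps>0$ such that, for every slab of sufficiently large height $N$, the following event has probability at most $e^{-JN}$: the paths have no endpoint in the slab, cross it at least $k$ times, and leave an $\eps$-straight geodesic.
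\end{lemma}

\begin{proof}
Choose $J<J'<\inf_{j\ge k}J_j$, and an integer $K$ with $cK>J'$, where $c$ is as in (X2). A loop around the cylinder blocks the geodesic, so $p_j\le e^{-cjL}$. We can therefore fix an integer $b$ such that $(1-1/b)J'>J$, and $p_j(L,C/b)\le e^{-J'L}$ for all $j\ge k$ and all large $L$.

For $0\le i\le i_*=Kb^2$, divide the slab into $b^i$ equal {\it windows} of height $L_i=N/b^i$. Take $\eps$ much smaller than $b^{-i_*}$. Let $V_i$ be the mean number of crossings per window at level $i$. It is nondecreasing in $i$.

On our event, no crossing of a window of level $i_*$ has a loop in its middle third. By (X1) and (X2), the case $V_{i_*}>K$ then has probability $O(e^{-cKN})$. Here and below, the union bounds have a number of terms independent of $N$.

If $V_{i_*}\le K$, there is $i<i_*$ with $V_{i+1}-V_i\le b^{-2}$. Call a window of level $i$ {\it clean} if each of its $b$ subwindows has the same number of crossings as the window itself. At most $b^{i+1}(V_{i+1}-V_i)\le b^{i-1}$ windows are not clean.

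In a clean window, no crossing descends by more than $2L_{i+1}$, and the other pieces of path stay within $L_{i+1}$ of the sides. By Lemma \ref{stab}(c), the crossings alone leave a $(C/b)$-straight geodesic there. There are at least $k$ of them. Sum over $i$, over the set of clean windows, and over their numbers of crossings. By (X1), the result is $O(e^{-(1-1/b)J'N})$.
\end{proof}

\subsection{Steering the arms}

We next bring the two ends of a channel into a standard position, at small cost.

\begin{lemma}\label{steer}
Put $\ell=\sqrt\eps\,L$. Start $k$ independent Brownian motions on the line $y=-\ell$, with $|x|\le1/16$, and stop them at $y=L+\ell$. With probability at least $e^{-C\ell}p_k(L,\eps)$ they form a {\rm block}, in the following sense:
\begin{itemize}
\item[(B1)] they stay above $y=-\ell-1$, and outside the slab $[0,L]$ they lie in the tubes $|x|\le1/8$ (mod $2\pi$);
\item[(B2)] none of them descends by more than $2\ell$;
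\item[(B3)] a channel of the slab $[-\ell,L+\ell]$ contains a $C\eps$-straight geodesic, parametrized by $[0,L]$, from $\pi$ to a point of $\pi+2\pi\Z+iL$.
\end{itemize}
\end{lemma}

\begin{proof}
Take crossings realizing the event that defines $p_k$, with geodesic $\sigma$. Keep only their first passages across $[a,L-a]$, where $a=2\eps L$. By (X3), the $k$-tuples so obtained have $\nu^{\otimes k}$-measure at least $c\,p_k$. An arc $\Gamma$ of $\sigma$ crosses this smaller slab, at distance at least $\delta=e^{-C\eps L}$ from the arms. We describe the lower end; the upper one is symmetric.

Choose lifts so that $\Gamma$ starts at a point $p$ with $0\le\mathrm{Re}\,p<2\pi$, and the $j$th arm at a point $z_j$ between $p-2\pi$ and $p$. Prolong $\Gamma$ by the polygon $p,\ p-i,\ \pi$. Join $z_j$ to the prescribed starting point by the polygon through $p-\pi-i$ and $0$. Let $U_j$ be the union of the discs of radius $c\min(1,\delta+|\zeta-z_j|)$ centred at the points $\zeta$ of the latter polygon, with $c$ small.

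In the last-exit decomposition, the piece preceding the crossing is weighted by a Green function. Confining it to $U_j$ leaves the Green function of $U_j$ between the starting point and $z_j$. A Harnack chain of $O(\ell)$ discs bounds this below by $e^{-C\ell}$. The piece following the crossing is treated in the same way. The crossings themselves carry $\nu$ times a mass of order $1/L$. This gives the stated probability, together with (B1) and (B2).

The first leg of each polygon leaves the line $y=a$ nontangentially. So the new pieces reduce the distance from a point of $\Gamma$ to the arms by at most a constant factor. At depth $t$, the prolongation of $\Gamma$ is at distance at least $c\min(1,\delta+t)$ from all arms. By (\ref{koebe}), the new hyperbolic distance from $\pi$ to $\sigma(5\eps L)$ is thus $O(\eps L)$. Near $\sigma[5\eps L,L-5\eps L]$ the obstacles have not changed. Parts (c) and (b) of Lemma \ref{stab} give (B3).
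\end{proof}

\section{The exact exponent}

\begin{proposition}
$J_k=I_k(\alpha,\lambda)$ for every $k\ge2$.
\end{proposition}

\subsection{Conformal restriction}

Let $\mathcal K$ be the filled union of $k$ independent Brownian excursions from $0$ to $\infty$ in $\HH$. Set
$$\kappa=\tfrac83,\qquad\rho_0=\tfrac23(s_k-7)\ge0,\qquad\rho_1=\rho_2=2,\qquad\Delta(\rho)=\tfrac1{32}\rho(3\rho+4).$$
We use the following known description.\footnote{G. F. Lawler, O. Schramm and W. Werner, {\it Conformal restriction: the chordal case}, {\it J. Amer. Math. Soc.} {\bf 16}, pp.~917--955 (2003); W. Werner, {\it Ann. Fac. Sci. Toulouse} {\bf 13}, pp.~121--147 (2004); see the summary in H. Wu, arXiv:1304.5712, Section 2.2. The joint Markov property is that of two flow lines of a free field: J. Miller and S. Sheffield, {\it Imaginary geometry I}, {\it Probab. Theory Related Fields} {\bf 164}, pp.~553--705 (2016).} The set $\mathcal K$ is a restriction sample of exponent $k=\Delta(\rho_0+4)$. Its right boundary $\gamma_2$ is an ${\rm SLE}_\kappa(\rho_0+2)$. Given $\gamma_2$, its left boundary $\gamma_1$ is an ${\rm SLE}_\kappa(\rho_0)$. The two curves are simple and meet only at $0$.

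Map out initial arcs of both curves by the hydrodynamically normalized map $g$. Let $x_1<x_0<x_2$ be the images of the left tip, of the origin seen from between the curves, and of the right tip. Either curve then continues as a Loewner chain driven by
$$dx_j=\sqrt\kappa\,dW+\kappa\,\partial_j\log Z\,dt,\qquad Z=\prod_{i<l}|x_i-x_l|^{\rho_i\rho_l/2\kappa},$$
where $W$ is a standard Brownian motion.

Let $\Phi$ map out a hull disjoint from $[x_1,x_2]$, with $\Phi(z)\sim z$ at infinity. The restriction martingale is $\prod_j\Phi'(x_j)^{\Delta(\rho_j)}Z(\Phi(x))/Z(x)$. It is at most $1$, and it vanishes when a curve hits the hull. Its exponents add up to $k$. By the Nevanlinna representation, $(\Phi^{-1})'$ is convex and at least $1$ on $\Phi([x_1,x_2])$. Hence
\begin{equation}\label{avoid}
\PP(\text{both curves avoid the hull})\ge\min\big(\Phi'(x_1),\Phi'(x_2)\big)^k .
\end{equation}
Unbounded hulls are covered by exhaustion.

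\subsection{A martingale on the cylinder}

\subsubsection{The periodic Loewner chain}

First run each curve until it leaves the disc of radius $1/10$. Let $D_t$ be the complement in $\HH$ of the two arcs and of all their translates. Let $G_t:D_t\to\HH$ be the periodic conformal map with $G_t(z)=z-it+o(1)$ at $i\infty$. From the initial time $t_0$ on, grow both curves at equal rates:\footnote{For It\^o calculus in this common parametrization, see V. O. Healey and G. F. Lawler, arXiv:2002.04128.}
$$\partial_tG_t=\tfrac12\cot\frac{G_t-\theta_1}2+\tfrac12\cot\frac{G_t-\theta_2}2 .$$
Write $F_t=G_t^{-1}$, $\psi=g\circ F_t$, $\theta_j=\psi^{-1}(x_j)$ for $j\le2$, and $\theta_3=G_t(\pi)$. Thus $\theta_1<\theta_0<\theta_2<\theta_3<\theta_1+2\pi$. Put
$$A_t=-\log G_t'(\pi),\qquad S_t=\sum_{j=1,2}\sin^{-2}\frac{\theta_3-\theta_j}2,\qquad\Psi_t=\sum_{j=1,2}\psi'(\theta_j)^2 .$$
The chain stops when a curve meets a translate of one of the two curves. A translate of $\pi$ is then enclosed, so $S_t$ blows up.

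By the distortion theorems, the curves have maximal height between $t$ and $t+\log4$, and $F_t(z)=z+it+O(1)$ for $\mathrm{Im}\,z\ge1$. We shall also need
\begin{equation}\label{avg}
\int_t^{t+1}(S_r+\Psi_r)\,dr\le C(1+A_{t+1})^2 .
\end{equation}
Indeed $dA_t/dt=S_t/4$, while $\Psi_t$ is the growth rate of the half-plane capacity of the two arcs. It is therefore enough to see that their diameter is $O(1+A_t)$. They lie between the geodesic $y\mapsto F_t(\theta_3+iy)$ and its translate. For $y\le e^{-A_t}$, this geodesic is within distance $1$ of $\pi$, by Julia's lemma. After a further hyperbolic length $A_t+O(1)$, hence a Euclidean length $O(1+A_t)$, it is above the curves. This proves (\ref{avg}).

\subsubsection{The martingale}

For a parameter $v>0$, put $\rho_3=\frac23(v-1)$ and $\Sigma=\sum_{l=0}^3\rho_l=\frac23(s_k+v-2)$. Then $\Delta(\rho_3)=(v^2-1)/24$. Define\footnote{Partition functions of this form, with a spiral factor, appear in E. Krusell, Y. Wang and H. Wu, arXiv:2405.07082, and in C. Huang, E. Peltola and H. Wu, arXiv:2509.22045.}
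$$\widetilde Z=\exp\Big(\frac{\lambda\Sigma}{4\kappa}\sum_{l=0}^3\rho_l\theta_l\Big)\prod_{0\le i<l\le3}\Big|\sin\frac{\theta_i-\theta_l}2\Big|^{\rho_i\rho_l/2\kappa}.$$
For $j=1,2$, differentiation and the identity $(\cot a-\cot b)\cot(a-b)=-1-\cot a\cot b$ give
\begin{equation}\label{null}
\frac\kappa2\partial_j^2\widetilde Z+\sum_{l\ne j}\Big[\cot\frac{\theta_l-\theta_j}2\,\partial_l-\frac{\Delta(\rho_l)}{2\sin^2\frac{\theta_l-\theta_j}2}\Big]\widetilde Z=-\chi\widetilde Z,\qquad\chi=\frac{(1-\lambda^2)\Sigma^2-4}{8\kappa}.
\end{equation}
We claim that
$$M_t^{v}=e^{(\chi+5/48)t-\Delta(\rho_3)A_t}\,\frac{\widetilde Z}{Z}\,\prod_{j=0}^2\psi'(\theta_j)^{-\Delta(\rho_j)}$$
is a local martingale. It suffices to check this when one curve $\gamma_j$ grows alone. Start from an ordinary chordal ${\rm SLE}_{8/3}$, and let $H=\psi^{-1}$. At the driving point, in chordal time,
$$\dot H=-3H'',\qquad\dot H'=\frac{H''^2}{2H'}-\frac43H'''-\frac16H'^3 .$$
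So $H'(x_j)^{5/8}e^{5t/48}$ is a local martingale, and tilting by it makes $\theta_j$ a Brownian motion of variance $\kappa t$. By (\ref{null}), we may tilt again by $e^{\chi t}\widetilde Z$, times the derivatives of the periodic flow at the other marked points raised to the powers $\Delta(\rho_l)$. The true law of $\gamma_j$ is the tilt by $Z$ and the corresponding chordal derivatives. The quotient of the two densities is a constant multiple of $M^v$, which proves the claim.

The initial value $M^v_{t_0}$ lies between two positive constants. On $[\theta_1,\theta_2]$ we have $1\le\psi'\le\Psi_t^{1/2}$, by convexity. Moreover $\sum\rho_l\theta_l=\Sigma\theta_3+O(1)$. Consequently
\begin{equation}\label{logM}
\log M_t^v=\phi(v)\,t-\frac{v^2-1}{24}A_t+O\big(1+|\theta_3-\lambda t|+\log S_t+\log\Psi_t\big),
\end{equation}
where
$$\phi(v)=\frac{(s_k+v-2)^2(1+\lambda^2)-4}{48}.$$
We now fix
$$v=\frac{(s_k-2)(1+\lambda^2)}{2\alpha-1-\lambda^2},\qquad\text{so that}\qquad\phi'(v)=\frac{\alpha v}{12},\qquad\phi(v)-\frac{v^2-1}{24}\,\alpha=I_k .$$

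\subsection{Demonstration that $J_k\ge I_k$}

Let the excursions reach height $2$ within $|x|\le1/16$, and then form a block, translated to have its top at $Y=L+2\ell+2$. Require that they never descend below $Y-1$ afterwards. An excursion is a Brownian motion weighted by its height. By Lemma \ref{steer}, this event has probability at least $e^{-C\ell}p_k(L,\eps)$. We show that it forces $M^v$ to be large.

Prolong the geodesic of the block vertically at both ends. This gives a path $\Gamma$ from $\pi$ to height $Y-2$, which separates $\mathcal K$ from its translates. So the chain is alive at every $t\in[Y-11,Y-10]$. Fix such a $t$.

{\it The walls of the channel are complete at time $t$.} Take the arc of either curve drawn during $[t-1,t]$. Added alone, it would raise the periodic capacity by at least $1/2$, since the other arc can only screen it. By Beurling's estimate, each curve has therefore reached height $t-C$.

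Let $a$ be the rightmost point of the excursions on the line $y=Y-4\ell$. The horizontal ray to its right avoids $\mathcal K$, so $a\in\gamma_2$. An excursion through $a$ stays below $Y-2\ell$ before that visit, and above $Y-6\ell$ after it. Together with the ray, these two pieces enclose the two parts of the domain to the right of $\mathcal K$. So $\gamma_2$ obeys the same two bounds. It has thus passed $a$ by time $t$, and stays above $Y-6\ell$ afterwards. The same holds for $\gamma_1$.

{\it The values of $A_t$ and $\theta_3$.} Let $\zeta_0=\pi+i$, and let $\zeta_1$ be the point of $\Gamma$ at height $Y-5$. By Lemma \ref{stab}(c), applied below height $Y-7\ell$, their hyperbolic distance in $D_t$ is $\alpha L+O(\ell)$.

A Brownian motion from $\zeta_1$ has probability at least $c$ of crossing either neighbouring tube just below height $t$. Hence both half-lines issued from $\theta_3$ have harmonic measure at least $c$ from $G_t(\zeta_1)=\zeta_1-it+O(1)$. This point is therefore at bounded hyperbolic distance from $\theta_3+i$. By Koebe's theorem, $G_t(\zeta_0)$ is at bounded hyperbolic distance from $\theta_3+ie^{-A_t}$. We conclude that
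$$A_t=\alpha L+O(\ell),\qquad\theta_3=\lambda L+O(\ell).$$

By (\ref{avg}), we can choose $t$ in our interval with $S_t+\Psi_t\le CL^2$. Then (\ref{logM}) gives $\sup_t\log M^v_t\ge I_kL-C\ell$. The maximal inequality yields $p_k(L,\eps)\le e^{-I_kL+C\ell}$, whence $J_k\ge I_k$.

\subsection{Demonstration that $J_k\le I_k$}

\subsubsection{The tilted law}

The martingale $M^v$ is bounded until $t+S_t+|\theta_3|$ reaches any given level. Tilting by it up to these times defines a law $\QQ$. Under $\QQ$ the interaction terms cancel in $\sum\rho_l\theta_l$, which is a Brownian motion with drift $\lambda\Sigma$. So $\theta_3-\lambda t$ is locally bounded, and is $o(t)$.

For every $v'>0$, the ratio $M^{v'}/M^v$ is a positive local $\QQ$-martingale, and is therefore almost surely bounded. This means that
\begin{equation}\label{comp}
\big(\phi(v')-\phi(v)\big)t+\frac{v^2-v'^2}{24}A_t+(v-v')\Lambda_t\le O(1+|\theta_3-\lambda t|),
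\end{equation}
where $\Lambda_t=-\frac18\sum_{j\le2}\rho_j\log\sin\frac{\theta_3-\theta_j}2$ lies between $c\log(S_t/2)$ and $C\log S_t$.

Take first $v'<v$. Then $S_t$ is locally bounded, so the chain lives forever under $\QQ$. Letting $v'\uparrow v$ gives $\limsup A_t/t\le\alpha$. Each late unit interval then contains a time with $S_t\le Ct$. At those times, letting $v'\downarrow v$ gives $\liminf A_t/t\ge\alpha$. Returning to $v'<v$, we find $\limsup\Lambda_t/t=O(v-v')$. Thus, $\QQ$-almost surely,
$$A_t=\alpha t+o(t),\qquad\theta_3=\lambda t+o(t),\qquad\log S_t=o(t).$$

Let $\tau$ be the first time after $L$ at which $\Psi_t\le L^3$. By (\ref{avg}), the event
\begin{equation}\label{good}
\tau\le L+1,\qquad|A_t-\alpha t|+|\theta_3-\lambda t|+\log S_t\le\eps L\quad\text{for all }t\le\tau
\end{equation}
has $\QQ$-probability at least $1/2$. By (\ref{logM}), its original probability is at least $e^{-(I_k+C\eps)L}$.

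\subsubsection{The resulting channel}

Assume (\ref{good}), and put $\delta=e^{-\eps L}$. The driving points stay at distance at least $\sqrt\delta$ from $\theta_3$ (mod $2\pi$). So the flow contracts the disc of radius $\delta$ about $\theta_3$, and $G_\tau\circ F_t$ is univalent on that disc, with derivative $e^{A_t-A_\tau}$ at the centre.

By Koebe's theorem, $F_t(\theta_3(t)+i\delta/2)$ is then at bounded hyperbolic distance in $D_\tau$ from $F_\tau(\theta_3(\tau)+i\delta e^{A_t-A_\tau})$. The former point is within $O(\eps L)$ of $F_t(\theta_3(t)+i)=(\lambda+i)t+O(\eps L)$. Hence
$$\sigma(t)=F_\tau\big(\theta_3(\tau)+i\delta e^{-\alpha(L-t)}\big),\qquad0\le t\le L,$$
is a $C\eps$-straight geodesic of $D_\tau$.

It remains to protect it from the rest of $\mathcal K$. Let $U$ be $\HH$ minus the half-discs of radius $\delta$ about the points $\theta_3(\tau)+2\pi\Z$. Its normalized map onto $\HH$ has derivative $1-O(\delta)$ at $\theta_1$ and $\theta_2$. By (\ref{avoid}), the curves stay in $F_\tau(U)$ forever with conditional probability at least $L^{-C}$. In that case, trim $\sigma$ by $O(\eps L)$ at both ends and apply Lemma \ref{stab}(c). The excursions leave a $C\eps$-straight geodesic in the slab $[0,L]$.

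Lemma \ref{ret} now gives $\inf_{j\ge k}J_j\le I_k$. For $j>k$ we already know that $J_j\ge I_j\ge I_{k+1}>I_k$. Hence $J_k\le I_k$, and the Proposition is proved.\qed

\section{The fine geometry of the shadows}

\subsection{Covering the flats}

\subsubsection{Flats of a given type}

We may restrict attention to paths in a fixed ball, and to a compact chart of flats on which $\pi_E$ is chosen smoothly. Cover the chart by $O(e^{2(d-1)n})$ balls of radius $e^{-n}$. Fix $\eta>0$.

Let $E^*\in\F_m(\alpha,\lambda)$, and let $E$ be the centre of a ball containing $E^*$. In the slab $[\eta n,(1-\eta)n]$, the logarithmic coordinates of $P_EB$ and $P_{E^*}B$ differ by $O(e^{-\eta n})$. No piece of $B$ is contained in a flat. So, for large $n$, the path $P_EB$ crosses the slab at least $2m$ times and has no endpoint in it. By Lemma \ref{stab}, it leaves an $\eps$-straight geodesic there, for any given $\eps$.

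By Lemma \ref{ret} and the Proposition, a given centre has these properties with probability at most $e^{-(1-2\eta)(I-\eta)n}$. Summing over the balls, and letting $\eta\to0$, proves Theorem \ref{T1}(b).

\subsubsection{Flats of arbitrary type}

For $\F_m$ the channel may be so narrow that a small change of flat closes it. We therefore use windows of a fixed height $L$.

Let $\mathcal N$ be the set of $2m$-tuples of paths whose union contains no loop around the cylinder. After reaching height $1$, a $\nu$-crossing is a Brownian motion conditioned on an event of probability $1/L$. By (\ref{xi}), $\nu^{\otimes2m}(\mathcal N)\le e^{-\xi(2m)L+o(L)}$.

Almost every tuple outside $\mathcal N$ is at positive uniform distance from $\mathcal N$. Indeed, cut the paths into finitely many small pieces. A loop around the cylinder yields a cycle of successively intersecting pieces with nonzero winding. Almost surely, all these intersections persist under small perturbations, since Brownian paths have no touchings.\footnote{T. van de Brug, F. Camia and M. Lis, {\it Probab. Theory Related Fields} {\bf 166}, pp.~553--584 (2016). A Brownian path closes loops around the point where it first meets another piece.} The bound above therefore also holds for some neighbourhood $\mathcal N'$ of $\mathcal N$.

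If $E^*\in\F_m$, no small loop of its shadow surrounds its image. Divide the slab $[\eta n,(1-\eta)n]$ into windows of height $L+2$. For large $n$, in every window, the inner passages of the first $2m$ crossings of $P_EB$ belong to $\mathcal N'$. By (X1) and (X3), each window costs $e^{-\xi(2m)L+o(L)}$. Letting $n\to\infty$, then $L\to\infty$ and $\eta\to0$, proves part (b) of Theorem \ref{T2}.

The upper bounds in (c) follow, since the direction is a Lipschitz function of the line. Moreover $I_{2m}(\frac12(s_{2m}-1),0)=\xi(2m)$. It thus remains only to prove the lower bounds of Theorem \ref{T1}. From now on,
$$q=\min(m,d-1),\qquad I<2q .$$

\subsection{Building a point of given type}

\subsubsection{Blocks of fixed duration}

By the Proposition, for each $\eps$ there are arbitrarily large $L$ with $p_{2m}(L,\eps)\ge e^{-(I+\eps)L}$. Map a block to the plane by $z=e^{\ell+y+ix}$, so that its arms run outward and the slope $\lambda$ is preserved. Put $R=Le^{L+2\ell}$.

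Consider $2m$ planar Brownian motions, defined on the time interval $[1,R^2]$ and started at $1$. Let $\A$ be the event that they form a block up to the radius $R/L$, then stay in $\{|\arg z|\le\frac14,\ \frac R{2L}\le|z|\le2R\}$, and end within $R/100$ of the point $R$. The block lasts more than $R^2/2$ with probability at most $e^{-cL^2}$, and the last stage costs a power of $L$. Hence
$$p:=\PP(\A)\ge R^{-I-o(1)},$$
where $o(1)$ tends to zero with $\eps$.

\subsubsection{Sharing the cost between the strands}

Group the arms into $m$ pairs, called {\it strands}. Two nearby flats may meet one strand at almost the same place, and the others far apart. We must therefore prevent a single strand from carrying most of the cost.

For $V\subset\{1,\dots,m\}$, let $g_V$ be the conditional probability of $\A$ given the strands in $V$. Discard the part of $\A$ where some $g_V<2^{-m-1}p$, which has mass at most $p/2$. Split the rest according to the dyadic intervals $[a_V,2a_V)$ containing the $g_V$. One class has mass $p'\ge pR^{-o(1)}$. Since $\PP(g_V\ge a_V)\le p/a_V$, Finner's form of H\"older's inequality\footnote{H. Finner, {\it Ann. Probab.} {\bf 20}, pp.~1893--1901 (1992). If events depend on subsets of a family of independent variables, and each variable is used $n$ times, the probability of their intersection is at most the product of the $n$th roots of their probabilities.} gives
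$$p'^{\binom{m-1}{i-1}}\le\prod_{|V|=i}\frac p{a_V}\qquad(1\le i\le m).$$
Replace $\A$ by a compact subset of this class with at least half its mass. Let $b_V\le2a_V$ be the supremum of its conditional probability given the strands in $V$. Then
\begin{equation}\label{share}
\text{the geometric mean of }\ b_V/\PP(\A)\ \text{ over }|V|=i\ \text{ is at most }\ R^{\,iI/m+o(1)}.
\end{equation}

A {\it round} consists of the $m!$ copies of $\A$ obtained by permuting the strands. We form a sequence $\A_1,\A_2,\dots$ out of complete rounds, with $\eps\to0$. Let $R_i$ be the corresponding ratios, and put $r_0=1$, $r_i=r_{i-1}/R_i$. We repeat each round often enough that $\log R_{i+1}=o(\log1/r_i)$.

\subsubsection{Concatenation}

Let $2m$ arms $X:[0,1]\to\C$ start at $0$. We say that they satisfy {\it condition $i$} if the paths
$$t\mapsto1+r_i^{-1}\big(X(r_i^2t)-X(r_i^2)\big),\qquad1\le t\le R_i^2,$$
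belong to $\A_i$. This involves only their increments on $[r_i^2,r_{i-1}^2]$.

\begin{lemma}\label{glue}
If all the conditions hold, then $0$ is of type $(\alpha,\lambda)$ for the union of the arms. It is joined to infinity, outside the arms, by a curve in $\{|z|<\varrho\}\cup\R_-$. Here $\varrho$ is as small as we wish if the first block is long enough.
\end{lemma}

\begin{proof}
Summing the errors at the ends of the blocks gives $|X(r_i^2)-r_i|\le r_i/50$. Near the geodesic of block $i$, this shift is at most $e^{-\ell/2}$ in logarithmic coordinates, so Lemma \ref{stab}(c) applies. Between two such geodesics the arms lie in the tubes $|x|\le1/2$. The geodesics, joined along the negative axis, form the required curve.

Let $D$ be the channel of $\{y>1\}$ containing this curve, and let $\zeta_i$ be its point at height $y_i=\log1/r_i$. By (B3),
$$\zeta_{i+1}-\zeta_i=(\lambda+\sqrt{-1}+o(1))\log R_{i+1},\qquad d_D(\zeta_i,\zeta_{i+1})=(\alpha+o(1))\log R_{i+1}.$$
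Consider the two horizontal crosscuts of $D$ met by the curve at heights $y_i\pm1$. Each passes at bounded hyperbolic distance from $\zeta_i$, and their extremal distance is at least $c$. Map $D$ onto the disc, sending $\zeta_i$ to $0$. Their images then have diameters at least $c$, and hence mutual distance at least $c'$.

For $a<i<b$, the geodesic from $\zeta_a$ to $\zeta_b$ meets both crosscuts. It therefore passes at bounded distance from $\zeta_i$. Distances are thus additive, up to $O(1)$ at each junction. The geodesics from $\zeta_1$ to $\zeta_b$ converge to a ray passing near all the $\zeta_i$. Since $y_{i+1}-y_i=o(y_i)$, this ray has the required asymptotics.
\end{proof}

\subsection{The second moment}

\subsubsection{A random measure on flats}

Let $E_0=\{x_1=x_2=0\}$, with $\pi_{E_0}x=x_1+ix_2$. Let $\mathcal U$ be an arbitrarily small compact neighbourhood of $E_0$. Its flats are graphs of affine maps from $E_0$ to $\C$, and $dE$ denotes Lebesgue measure on these maps. Choose $o_1,\dots,o_m\in E_0$, any $q$ of them affinely independent. Fix a small $\eta>0$.

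For the moment, start $B$ at the unit vector $e_1$ and run it for a time $T_0=4m+1$. For $t_j\in[4j-2,4j-1]$, the $j$th strand consists of the two arms
$$X_j^\pm(t)=\pi_E(B_{t_j\pm t}-B_{t_j}),\qquad0\le t\le1 .$$
Let $\mathcal G_n(\mathbf t,E)$ be the following event:
\begin{itemize}
\item conditions $1,\dots,n$ hold;
\item each arm satisfies $|X|\le2r_n$ on $[0,r_n^2]$ and $|X(r_n^2)-r_n|\le r_n/100$;
\item $|P_EB_{t_j}|\le r_n$ for all $j$, and $|P_EB-1|\le1/10$ outside the intervals $[t_j-1,t_j+1]$;
\item the component of $B$ parallel to $E$ is $\frac{1-\eta}2$-H\"older with a large fixed constant, is close to $o_j$ at time $t_j$, and is close to $0$ at time $T_0$.
\end{itemize}
The parallel component is independent of the shadow. Given the arms, each of the $m$ pieces leading to a strand has to end in a prescribed disc of radius $r_n$ near $1$. So, with $\Pi_n=\prod_{i\le n}\PP(\A_i)$, we have $\PP(\mathcal G_n)\ge c\,\Pi_nr_n^{2m}$. The measure
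$$\mu_n(dE)=\Big(\Pi_n^{-1}r_n^{-2m}\int\mathbf1_{\mathcal G_n(\mathbf t,E)}\,d\mathbf t\Big)dE$$
on $\mathcal U$ therefore has expected mass at least $c$.

\subsubsection{Two flats}

Consider $(\mathbf t,E)$ and $(\mathbf t',E')$, and put $\delta_j=\max(|t_j-t_j'|^{1/2},r_n)$. Relabel the strands so that $\delta_1\le\dots\le\delta_m$. On $\mathcal G_n$, the arms satisfy $c\,t^{(1+\eta)/2}\le|X(t)|\le Ct^{(1-\eta)/2}$ for $t\ge r_n^2$. If both events hold, it follows that
\begin{equation}\label{geom}
\dist(B_{t_j},E')\le C\delta_j^{1-\eta},\qquad\max\big(\dist(E,E'),r_n\big)\ge c\,\delta_m^{1+\eta}.
\end{equation}

From both events, delete each condition whose time interval meets some $[\delta_j^2/3,2\delta_j^2]$. There are boundedly many of these, so the loss is at most a factor $C\delta_1^{-\eta}$. When $\delta_j>r_n$, the remaining conditions do not involve the middle third of the interval between $t_j$ and $t_j'$. We now bound the probability in four steps.

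\begin{enumerate}
\item Given the increments on the intervals $[4j-3,4j]$, the points $B_{t_j}$ have a bounded joint density. We may thus treat them as independent of those increments, with Lebesgue measure near the $o_j$. The constraints $|P_EB_{t_j}|\le r_n$ give a factor $Cr_n^{2m}$.
\item Integrating over the middle third, the constraint $|P_{E'}B_{t'_j}|\le r_n$ gives $Cr_n^2\delta_j^{-2}$. This bound is trivial if $\delta_j=r_n$.
\item For a remaining condition $i$ of the second event, let $V$ be the set of $j$ for which its time interval lies above $2\delta_j^2$. For $j\notin V$, it uses increments which enter no other remaining condition. Integrating over these gives at most $b_V$.
\item Each remaining condition $i$ of the first event gives $\PP(\A_i)$.
\end{enumerate}

Between the scales $\delta_j$ and $\delta_{j+1}$, with $\delta_{m+1}=1$, we have $V=\{1,\dots,j\}$. Apply (\ref{share}) to each complete round, and absorb the incomplete ones in the error. We obtain
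\begin{equation}\label{two}
C\,\Pi_n^2\,r_n^{4m}\,\delta_1^{-C\eta}\prod_{j=1}^m\delta_j^{-2-I/m}.
\end{equation}
Steps 2 to 4 hold for each fixed position of the points $B_{t_j}$. We may therefore keep the first constraint of (\ref{geom}), and integrate over $E'$ before performing step 1.

\subsubsection{The energy}

Take $0<\beta'<2q-I$, and put $\beta=\beta'+2(d-1-q)$. As coordinates for $E'$, use its transverse positions at $B_{t_1},\dots,B_{t_q}$ and at $d-1-q$ further points in general position. By (\ref{geom}), the integral over $E'$ of the kernel $\max(\dist(E,E'),r_n)^{-\beta}$ is at most
$$C\delta_1^{-C\eta}\,\delta_m^{-\beta'}\prod_{j\le q}\delta_j^2 .$$
The times $\mathbf t'$ with given dyadic orders of the $\delta_j$ have measure $O(\prod\delta_j^2)$. The expected energy of $\mu_n$ for this kernel is therefore at most
\begin{equation}\label{energy}
C\sum_{\substack{\delta_1\le\dots\le\delta_m\le1\\ \text{dyadic}}}\delta_1^{-C\eta}\,\delta_m^{-\beta'}\prod_{j\le q}\delta_j^2\prod_{j\le m}\delta_j^{-I/m}.
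\end{equation}
Such a sum converges if, for each $i$, the exponents of $\delta_1,\dots,\delta_i$ have a positive total. Up to $C\eta$, these totals are $2\min(i,q)-iI/m$ for $i<m$, and $2q-I-\beta'$ for $i=m$. All are positive, so the energy is bounded when $\eta$ is small.

For directions in $\R^3$, with $m\ge2$, use instead the angle between $E$ and $E'$ raised to the power $-\beta$, where $\beta<\min(2,4-I)$. The slope of $E'$ is proportional to the difference of its two transverse positions. The integral over $E'$ is then at most $C\delta_1^{2-C\eta}\delta_2^{2-\beta}$. So $\delta_2^{-\beta}$ replaces $\delta_m^{-\beta'}$ in (\ref{energy}), and the sum still converges.

The kernels are bounded below, so the total masses are bounded in $L^2$. By the Paley--Zygmund and Markov inequalities, with positive probability a subsequence of $\mu_n$ converges to a nonzero measure of finite $\beta$-energy. Since the $\A_i$ are compact, each flat in its support is visited at $m$ times at which all the conditions hold. Lemma \ref{glue} applies, and the rest of the shadow stays near $1$. By Frostman's criterion, {\it these flats, or their directions, have dimension at least $\beta$ with positive probability.} Call this outcome a {\it success}; it includes $|B_{T_0}-e_1|\le1/5$.

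\subsection{From positive probability to probability one}

A success on a small time interval may be hidden by the rest of the path. In the plane, one overcomes this by a zero--one law at an extreme point.\footnote{See Kiefer and M\"orters, {\it op. cit.}} Here an extreme point is exposed only to directions nearly parallel to its supporting hyperplane. We first need a probability that stays positive as $\mathcal U$ shrinks.

Say that a compact path has property $\mathcal P(a)$ if the following holds for every $\theta>0$. Consider the flats of its set $\F_m(\alpha,\lambda)$ with $\|\pi_E-\pi_{E_0}\|\le\theta$, whose channel is joined to infinity within $\{\mathrm{Re}\,z\le a+\theta\}$ in the complement of the shadow. These flats (or, for part (c), their directions) have dimension at least $\beta$. The property is increasing in $a$ and is covariant under translation and scaling. It is unaffected by adding or removing compact pieces of path in $\{x_1>a\}$.

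\subsubsection{Many trials}

Let $\mathcal C$ be the cone of vectors making an angle greater than $\theta_0$ with the half-hyperplane $\{x_2=0,\ x_1\le0\}$. A Brownian motion started within $1/5$ of $e_1$ stays in $\frac12e_1+\mathcal C$ for a time $t\ge1$ with probability of order $t^{-\omega/2}$. The order is the same if its final first coordinate is also required to exceed a fixed multiple of $\sqrt t$.\footnote{R. D. DeBlassie, {\it Probab. Theory Related Fields} {\bf 74}, pp.~1--29 (1987); R. Ba\~nuelos and R. G. Smits, {\it ibid.} {\bf 108}, pp.~299--319 (1997).} Here $\omega$ is the degree of the positive harmonic function of the cone. It tends to $1/2$ as $\theta_0\to0$, so we fix $\theta_0$ with $\omega<1$.

A point $x\in\frac12e_1+\mathcal C$ is at distance at least $c(1+|x|)$ from the half-hyperplane. If $\varrho$ and $\mathcal U$ are small, its shadow therefore avoids the curve of Lemma \ref{glue}.

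Run $B$ for a time $3NT_0$. For $N\le i<2N$, translate the path so that $B_{iT_0}=e_1$. Let $H_i$ be the event that the piece on $[iT_0,(i+1)T_0]$ is a success, that the rest lies in $\frac12e_1+\mathcal C$, and that both ends of the path have $x_1\ge\sqrt N$. If $p_{\mathcal U}>0$ is the probability of success, then
$$\PP(H_i)\asymp p_{\mathcal U}N^{-\omega},\qquad\PP(H_i\cap H_j)\le Cp_{\mathcal U}^2N^{-\omega}|i-j|^{-\omega}\quad(i\ne j),$$
with constants independent of $\mathcal U$. For the second bound, assign half of the gap between the two pieces to each event. Since $\omega<1$, some $H_i$ occurs with probability at least $c$ once $N$ is large, and $c$ does not depend on $\mathcal U$.

Rescale to unit time, and let $\mathcal U$ shrink along a sequence. With probability at least $c$, infinitely many of the resulting events occur. Hence, with positive probability, $B[0,1]$ has $\mathcal P(a)$ for some $a$ smaller than the first coordinates of both its ends.

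\subsubsection{The extreme point}

Look at the path from the minimum of its first coordinate. Given the time of that minimum, the two halves are independent, and their first coordinates are Brownian meanders. The law of a meander is equivalent to that of a three-dimensional Bessel process.\footnote{I. V. Denisov, {\it Theory Probab. Appl.} {\bf 28}, pp.~821--824 (1984); J.-P. Imhof, {\it J. Appl. Probab.} {\bf 21}, pp.~500--510 (1984).} The other coordinates remain Brownian.

Consider then two independent infinite paths from $0$ whose first coordinates are such Bessel processes. Define $\mathcal P(a)$ for this pair by truncating it after its last visits to $\{x_1\le a\}$. A Bessel process started above $a$ has a positive chance of never reaching $a$. So $\mathcal P(a)$ has positive probability for some $a>0$. By scaling, this probability is the same for all $a>0$.

The decreasing intersection $\bigcap_{a>0}\mathcal P(a)$ therefore has positive probability. It depends only on the germ of the pair at time $0$, so by Blumenthal's law it is almost sure. By the equivalence of laws, it also holds almost surely for $B[0,1]$ seen from its minimum. Letting $\beta$ increase to its limit completes the demonstration of Theorems \ref{T1} and \ref{T2}.\qed

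\subsection{Typical angles and spirals}

Minimizing (\ref{I}) over $\alpha$ gives
$$\min_\alpha I_{2m}(\alpha,\lambda)=\xi(2m)+\frac{(s_{2m}-1)^2}{48}\lambda^2,\qquad\text{attained at}\qquad\alpha=\frac{s_{2m}-1}2(1+\lambda^2).$$
For $m=1$ in the plane, we recover the parabola $\frac43-\frac34\lambda^2$ and the typical electrostatic angle $\pi/\alpha=\pi/3$. Each further visit narrows this angle. At a typical triple point of a shadow it equals $2\pi/(\sqrt{145}-1)$, about $33$ degrees.

Two cases are left open. When $I=2(d-1)$, the set has dimension zero, and we do not know whether it is empty. When $2m\le I<2(d-1)$, which requires $m<d-1$, we have only the upper bound. There the visits of the path no longer determine the flat, and its near returns may change the spectrum.

\end{document}
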